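\documentclass[12pt,reqno]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\newcommand{\sphere}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}

\title[The Stronger Chern Conjecture and Minimizing Hypercones]{Counterexamples to the Stronger Chern Conjecture and New Area-Minimizing Hypercones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\raggedbottom

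\begin{abstract}
We disprove the stronger version of Chern's conjecture formulated by Xu and Xu: for every \(\varepsilon>0\) there are closed embedded minimal hypersurfaces \(M^n\subset\sphere^{n+1}(1)\) on which \(S=|A|^2\) satisfies \(|S/n-7|<\varepsilon\) everywhere. Other examples satisfy \(|S/n-3|<\varepsilon\) and are products of arbitrarily many spheres. In large dimensions the cones over all these hypersurfaces minimize area, so a regular area-minimizing hypercone need not be isoparametric. For every large odd \(n\) we also obtain a non-flat area-minimizing hypercone in \(\R^{n+2}\) whose link is a smooth sphere.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Consider a closed connected minimal hypersurface \(M^n\) of the unit sphere \(\sphere^{n+1}\), with shape operator \(A\) and \(S=\tr(A^2)\). Its scalar curvature is \(n(n-1)-S\). If the principal curvatures are constant, \(M\) is called \emph{isoparametric}. In that case M\"unzner's theorems \cite{Munzner} give \(S=(g-1)n\) with \(g\in\{1,2,3,4,6\}\), so that \(S\) is one of
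\[
 a_1=0,\qquad a_2=n,\qquad a_3=2n,\qquad a_4=3n,\qquad a_5=5n.
\]

\textbf{Chern's conjecture} \cite{Chern,CdCK} is studied in three versions, which we quote from \cite{LXXZ}. The \emph{standard version} says that for fixed \(n\) the constant values of \(S\) form a discrete set. The \emph{refined version} says that \(M\) is isoparametric whenever \(S\) is constant. The \emph{stronger version}, due to Xu and Xu \cite{XuXu}, does not assume that \(S\) is constant. It asserts:
\begin{enumerate}
\item[(i)] if \(a_j\le S\le a_{j+1}\) on \(M\), where \(1\le j\le4\), then \(M\) is isoparametric and \(S\equiv a_j\) or \(S\equiv a_{j+1}\);
\item[(ii)] if \(S\ge5n\) on \(M\), then \(M\) is isoparametric and \(S\equiv5n\).
\end{enumerate}

The case \(j=1\) of (i) goes back to Simons \cite{Simons}, Chern, do Carmo and Kobayashi \cite{CdCK}, and Lawson \cite{Lawson}. Peng and Terng \cite{PengTerng} found a gap above \(n\), and Ding and Xin \cite{DingXin} obtained one of size proportional to \(n\) without assuming constancy. For constant \(S\), Chang \cite{Chang} settled dimension three, and Li, Xu, Xu and Zhao \cite{LXXZ} have shown that \(S>n\) forces \(S>8n/5\) when \(n\ge4\). If \(\tr(A^3)\) is constant as well, the sharp bound \(S\ge2n\) is known \cite{GTYZ,Guan}. Under the same hypothesis Tan, Tang, Xie and Yan \cite{TTXY} proved that the values of \(S\) on embedded hypersurfaces form a locally finite set.

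These results all support the conjecture. We show that its stronger version is false, even for embedded hypersurfaces on which \(S/n\) is as close to a constant as we please.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(a)] For each \(k\ge1\) there are constants \(p(k)\) and \(C(k)\) with the following property. Let \(p_0,\dots,p_{k+1}\) be integers with \(p=\min p_i\ge p(k)\), and let \(n=k+\sum p_i\). Then \(\sphere^k\times\sphere^{p_0}\times\dots\times\sphere^{p_{k+1}}\) has a minimal embedding in \(\sphere^{n+1}\) with
\[
 |S/n-3|\le C(k)\,p^{-1/2}\le 1\quad\text{everywhere}.
\]
\item[(b)] For each \(0<\varepsilon<1\) there is an integer \(D\) such that, whenever \(D\) divides \(n+2\), the sphere \(\sphere^{n+1}\) contains a closed connected embedded minimal hypersurface with
\[
 |S/n-7|<\varepsilon\quad\text{everywhere}.
\]
\end{enumerate}
None of these hypersurfaces is isoparametric. In particular, assertion \textup{(ii)} is false.
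\end{theorem}

A hypercone in \(\R^{n+2}\) is \emph{regular} if its link is a smooth closed embedded hypersurface of \(\sphere^{n+1}\). To our knowledge, all regular area-minimizing hypercones found so far have isoparametric links; see \cite{BDG,Lawlor,TangZhang}. The hypersurfaces above show that this is not a general phenomenon.

\begin{theorem}\label{thm:cones}
For \(n\ge340\), the cone over each hypersurface in Theorem~\ref{thm:main} is area-minimizing. The number of homotopy types of non-isoparametric links of regular area-minimizing hypercones in \(\R^{n+2}\) grows faster than every power of \(n\).
\end{theorem}

Chern also asked whether an embedded minimal hypersphere of \(\sphere^{n+1}\) must be an equator. Hsiang \cite{Hsiang} found the first counterexamples, Tomter \cite{Tomter} treated even ambient dimensions, and Hsiang and Sterling \cite{HsiangSterling} obtained examples with stable cones. Whether a cone of this kind can minimize area seems to have remained open. For instance, the density bound of Ilmanen and White \cite{IlmanenWhite} carries a hypothesis of topological nontriviality which excludes such cones. We prove that they exist.

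\begin{theorem}\label{thm:sphere}
For every sufficiently large odd \(n\) there is a non-flat regular area-minimizing hypercone in \(\R^{n+2}\) whose link is diffeomorphic to \(\sphere^n\) and smoothly isotopic to an equator.
\end{theorem}

\begin{remark}
Our constructions use the equivariant method of Hsiang and Lawson \cite{HsiangLawson}, which has produced other embedded minimal products of spheres, for example those of Carlotto and Schulz \cite{CarlottoSchulz}. The spheres of Theorem~\ref{thm:sphere} have the symmetry used by Tomter and may coincide with examples in \cite{Tomter,HsiangSterling}. Our contribution is the pointwise control of \(S\) and what follows from it.
\end{remark}

All three theorems rest on letting the dimension tend to infinity. The volume of the orbits of a large symmetry group then concentrates at its maximum, and after rescaling it becomes a Gaussian weight. For Theorem~\ref{thm:main}(a) the limiting equation is that of self-shrinkers, and we perturb the round solution. Part (b) follows by pulling back under a Clifford map, which replaces \(S/n\) by \(2S/n+1\). For Theorem~\ref{thm:sphere} we carry out a shooting argument with constants independent of \(n\) and obtain \(S\le Cn\). In every case embeddedness gives a tubular neighborhood of width at least \(cn^{-1/2}\), by the tube lemma of \cite{TTXY}. A calibration of Lawlor's type needs only width \(3/(n+1)\).

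Section~\ref{sec:conventions} contains two reduction formulas. Section~\ref{sec:products} constructs the products of spheres, and Section~\ref{sec:spheres} constructs the minimal spheres. Section~\ref{sec:tubes} gives the calibration. Section~\ref{sec:proofs} completes the proofs and states what remains open.

\section{Conventions and reduction formulas}\label{sec:conventions}

All spheres \(\sphere^d\) have radius one. For a unit normal \(\nu\) we put \(A=-\overline\nabla\nu\) and \(H=\tr A\). The Laplacian is \(\Delta=\tr\nabla^2\). A hypercone is \emph{area-minimizing} if its intersection with each ball about the vertex has least mass among compactly supported integral currents with the same boundary.

\begin{lemma}\label{lem:product}
Let \(\Sigma^k\) be a closed embedded hypersurface of the open orthant \(\{x\in\sphere^{k+1}:x_0,\dots,x_{k+1}>0\}\), with unit normal \(\nu=(\nu_0,\dots,\nu_{k+1})\). Let \(p_i\ge1\) be integers, \(n=k+\sum p_i\), and \(f=\sum p_i\log x_i\). Then
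\[
 M=\{(x_0\omega_0,\dots,x_{k+1}\omega_{k+1}):x\in\Sigma,\ \omega_i\in\sphere^{p_i}\}
\]
is an embedded hypersurface of \(\sphere^{n+1}\), diffeomorphic to \(\Sigma\times\prod\sphere^{p_i}\), and
\begin{equation}\label{eq:product}
 H_M=H_\Sigma-\partial_\nu f,\qquad S_M=S_\Sigma+\sum_ip_i\frac{\nu_i^2}{x_i^2}.
\end{equation}
\end{lemma}

\begin{proof}
The map \((x,\omega)\mapsto(x_i\omega_i)_i\) is a diffeomorphism onto an open subset of \(\sphere^{n+1}\), and \((\nu_i\omega_i)_i\) is a unit normal of \(M\). Differentiating this normal along \(\Sigma\) gives the principal curvatures of \(\Sigma\). Differentiating along \(\sphere^{p_i}\) gives \(-\nu_i/x_i\) with multiplicity \(p_i\).
\end{proof}

A \emph{Clifford system} on \(\R^{2l}\) is a family of symmetric matrices \(P_0,\dots,P_m\) with \(P_iP_j+P_jP_i=2\delta_{ij}I\). One exists whenever \(2^m\) divides \(2l\). Indeed, start from \(P_0=1\) on \(\R\), pass from a system \((P_i)\) to the system formed by the matrices \(\left(\begin{smallmatrix}P_i&0\\0&-P_i\end{smallmatrix}\right)\) and \(\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)\), and finally take direct sums. The associated map
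\[
 \pi:\sphere^{2l-1}\to\R^{m+1},\qquad \pi_i(x)=\langle P_ix,x\rangle,
\]
comes from Ferus, Karcher and M\"unzner \cite{FKM}. Radeschi \cite{Radeschi} used it to pull back singular Riemannian foliations. We use it to pull back a single hypersurface.

\begin{lemma}\label{lem:lift}
Let \(1\le m<l\), let \(\pi\) be as above, and let \(y:\sphere^l\to\R^{m+1}\) be the projection to the first \(m+1\) coordinates. Let \(\Gamma\) be a closed connected embedded hypersurface of the open unit ball such that \(M=y^{-1}(\Gamma)\) is minimal in \(\sphere^l\). Then \(\widetilde M=\pi^{-1}(\Gamma)\) is a nonempty closed embedded minimal hypersurface of \(\sphere^{2l-1}\). At points lying over the same point of \(\Gamma\),
\begin{equation}\label{eq:lift}
 \frac{\widetilde S}{\dim\widetilde M}=2\,\frac{S}{\dim M}+1 .
\end{equation}
\end{lemma}

\begin{proof}
Each \(P_i\) is trace-free, and \(\nabla\pi_i=2(P_ix-\pi_ix)\). Hence
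\begin{equation}\label{eq:intertwine}
\begin{aligned}
 \langle\nabla\pi_i,\nabla\pi_j\rangle&=4(\delta_{ij}-\pi_i\pi_j),&\qquad \Delta\pi_i&=-4l\,\pi_i,\\
 \langle\nabla y_i,\nabla y_j\rangle&=\delta_{ij}-y_iy_j,&\Delta y_i&=-l\,y_i .
\end{aligned}
\end{equation}
Thus \(|\pi|\le1\), and \(\pi\) is a submersion where \(|\pi|<1\). This set is nonempty, because \(|\pi|\equiv1\) would give \(0=\Delta|\pi|^2=8(m-l)\). Its image is open and closed in the open ball, hence is the whole ball. So \(\widetilde M\) is a nonempty closed embedded hypersurface.

Near \(M\), the signed distance \(d\) to \(M\) is invariant under \(O(l-m)\). Therefore \(d=\phi\circ y\) and \(\Delta d=\chi\circ y\) for smooth functions \(\phi,\chi\) defined near \(\Gamma\). Put \(\tilde d=\frac12\phi\circ\pi\). By \eqref{eq:intertwine} and the chain rule, at corresponding points,
\[
 |\nabla\tilde d|=1,\qquad\Delta\tilde d=2\chi\circ\pi,\qquad
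 \langle\nabla\tilde d,\nabla\Delta\tilde d\rangle=4\langle\nabla d,\nabla\Delta d\rangle .
\]
Since \(\chi=0\) on \(\Gamma\), the hypersurface \(\widetilde M\) is minimal. Bochner's formula gives \(S+\dim M=-\langle\nabla d,\nabla\Delta d\rangle\) on \(M\), and likewise on \(\widetilde M\). So \(\widetilde S+\dim\widetilde M=4(S+\dim M)\). As \(\dim\widetilde M=2\dim M\), this is \eqref{eq:lift}.
\end{proof}

\section{Products of spheres with almost constant scalar curvature}\label{sec:products}

\begin{proposition}\label{prop:products}
Fix \(k\ge1\). If \(p=\min p_i\) is large enough, there is an embedded sphere \(\Sigma^k\) in the open orthant for which the hypersurface \(M\) of Lemma~\ref{lem:product} is minimal and satisfies \(S/n=3+O(p^{-1/2})\) everywhere. The lower bound for \(p\) and the implied constant depend only on \(k\).
\end{proposition}

\begin{proof}
Put \(q=\sum p_i\) and \(c_i=\sqrt{p_i/q}\). Use rescaled normal coordinates \(x=\exp_c(z/\sqrt{2q})\), where \(z\in c^\perp\subset\R^{k+2}\) and \(|z|\le2\sqrt k\). With \(\tau=|z|/\sqrt{2q}\) we have
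\[
 \frac{x_i}{c_i}=\cos\tau+\frac{z_i}{\sqrt{2p_i}}\,\frac{\sin\tau}{\tau}.
\]
Since \(q\ge p_i\), this function equals \(1+O(p_i^{-1/2})\), and its derivatives of order \(j\) are \(O(p_i^{-j/2})\). Taylor's formula gives, in the \(C^4\) norm,
\[
 p_i\log\frac{x_i}{c_i}=\sqrt{\frac{p_i}2}\,z_i-\frac{p_i|z|^2}{4q}-\frac{z_i^2}4+O(p_i^{-1/2}).
\]
The linear terms sum to zero because \(z\perp c\). Let \(\hat g\) be \(2q\) times the round metric and let \(\hat f=f-f(c)\). Then, in \(C^4\),
\begin{equation}\label{eq:gaussian}
 \hat g=|dz|^2+O(p^{-1}),\qquad \hat f=-\tfrac12|z|^2+O(p^{-1/2}).
\end{equation}
No bound on the ratios \(p_i/p_j\) has been used.

The equation \(H_\Sigma-\partial_\nu f=0\) is unaffected by scaling the metric. For the Euclidean metric and the weight \(-|z|^2/2\), it is solved by \(\Sigma_0=\{|z|=\sqrt k\}\). For a radial graph of height \(\varphi\) over \(\Sigma_0\), its left side is a \(C^1\) map of
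\((\varphi,\hat g,\hat f)\in C^{2,1/2}\times C^4\times C^4\) into \(C^{0,1/2}\). The derivative of this map in \(\varphi\) at the model solution is
\[
 \Delta_{\Sigma_0}+|A_{\Sigma_0}|^2+1=\Delta_{\Sigma_0}+2 .
\]
The eigenvalues of \(-\Delta_{\Sigma_0}\) are \(j(j+k-1)/k\), that is, \(0,1,2+2/k,\dots\). Hence the derivative is invertible. By \eqref{eq:gaussian} and the implicit function theorem, there is a solution \(\Sigma\) with \(\|\varphi\|_{C^{2,1/2}}=O(p^{-1/2})\). It is embedded, and it is smooth by elliptic regularity.

In the metric \(\hat g\), the second fundamental form of \(\Sigma\) has squared norm \(1+O(p^{-1/2})\). So \(S_\Sigma=2q(1+O(p^{-1/2}))\). Moreover
\[
 \sum_ip_i\frac{\nu_i^2}{x_i^2}=q\sum_i\nu_i^2\frac{c_i^2}{x_i^2}=q\bigl(1+O(p^{-1/2})\bigr).
\]
Since \(n=q+k\), the assertion follows from \eqref{eq:product}.
\end{proof}

\section{Minimal spheres with a linear curvature bound}\label{sec:spheres}

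This section proves the following statement.

\begin{proposition}\label{prop:spheres}
There is a constant \(C\) such that, for every sufficiently large odd \(n\), the sphere \(\sphere^{n+1}\) contains an embedded minimal hypersurface with \(S\le Cn\) which is smoothly isotopic to an equator but is not an equator.
\end{proposition}

Throughout, \(n=2l-1\) is large, and the constants \(c,C,\delta,R_1,\xi_0\) are positive and independent of \(n\).

\subsection*{The profile equation}
On \(\sphere^n\subset\mathbb C^l\) define \(\theta\in[0,\pi/4]\) by \(\sin2\theta=|\sum w_j^2|\). The level sets of \(\theta\) are the orbits of \(U(1)\times SO(l)\). They form the isoparametric family of a Clifford system with \(m=1\) \cite{FKM}. For \(0<\theta<\pi/4\) we have \(|\nabla\theta|=1\), and the principal curvatures are \(-\cot(\theta+j\pi/4)\), \(0\le j\le3\), with multiplicities \(1,l-2,1,l-2\). The two extreme levels are submanifolds of codimensions \(2\) and \(l-1\).

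Write the metric of \(\sphere^{n+1}\) away from its poles as \(\sech^2u\,(du^2+g_{\sphere^n})\), and put
\[
 x=\sqrt n\,u,\qquad y=\sqrt n\,\theta\in[0,Y],\qquad Y=\pi\sqrt n/4 .
\]
A curve with \((\dot x,\dot y)=(\cos\alpha,\sin\alpha)\) generates an invariant hypersurface. By the formula for a conformal change of metric, its principal curvatures are
\begin{equation}\label{eq:curvatures}
\begin{aligned}
 \kappa&=\sqrt n\,\dot\alpha\cosh u-\sinh u\sin\alpha,\\
 \lambda_j&=-\cot(\theta+j\pi/4)\cos\alpha\cosh u-\sinh u\sin\alpha,
\end{aligned}
\end{equation}
where \(\kappa\) is counted once and the \(\lambda_j\) have the multiplicities above. It is minimal exactly when
\begin{equation}\label{eq:ode}
 \dot\alpha=a(x)\sin\alpha-b(y)\cos\alpha,
\end{equation}
where
\[
 a(x)=\sqrt n\tanh u,\qquad b(y)=\frac{(n-3)\tan2\theta-2\cot2\theta}{\sqrt n}.
\]
Note that \(a\) is odd, \(|a|\le\min(|x|,\sqrt n)\), and
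\begin{equation}\label{eq:derivatives}
 0<a'\le1<b'=\tfrac2n\bigl((n-3)\sec^22\theta+2\csc^22\theta\bigr).
\end{equation}
As \(n\to\infty\), we have \(a\to x\) and \(b\to2y-1/y\) smoothly on compact subsets of \(\R\) and \((0,\infty)\). So the zero \(y_*\) of \(b\) tends to \(1/\sqrt2\), and \(b'(y_*)\to4\). Let \(B(y)=\int_{y_*}^yb\ge0\). Then \(e^{-B}\) is a multiple of \(\sin2\theta\cos^{l-2}2\theta\). From \(\cos2\theta\le e^{-2\theta^2}\) we get
\begin{equation}\label{eq:weight}
 e^{-B(y)}\le Cye^{-y^2/2}.
\end{equation}

We mostly consider \emph{graph solutions} \(y=y(x)\in(0,Y)\), for which \(|\alpha|<\pi/2\). They satisfy
\begin{equation}\label{eq:graph}
 \frac{d\alpha}{dx}=\frac{y''}{1+y'^2}=ay'-b .
\end{equation}
This equation is invariant under \(x\mapsto-x\). Each critical point of a nonconstant solution is either a nondegenerate maximum above \(y_*\) or a nondegenerate minimum below \(y_*\). Put
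\[
 \cE=e^{-B}\cos\alpha,\qquad W=-\log\cE=B(y)+\tfrac12\log(1+y'^2).
\]
Then
\begin{equation}\label{eq:energy}
 \dot\cE=-ae^{-B}\sin^2\alpha,\qquad W'=ay'^2 .
\end{equation}
Thus \(W\) decreases for \(x<0\) and increases for \(x>0\).

\subsection*{Three estimates for graph solutions}

\begin{lemma}\label{lem:growth}
If a graph solution is defined on \([0,L]\), with \(L\ge2\) and \(W(L)\le R\), then \(W(0)\le C(R)/\log L\).
\end{lemma}

\begin{proof}
On \([1,L]\) we have \(B\le W\le R\), so \(|b|\) and \(b'\) are at most \(C(R)\). Also \(a\ge1/2\) there, and \(\int_1^Lay'^2\,dx\le R\) by \eqref{eq:energy}. Hence \(\int_1^Ly'^2/a\,dx\le4R\). Multiply \eqref{eq:graph} by \(b/a\) and integrate by parts:
\[
 \int_1^L\frac{b^2}a\,dx=\Bigl[B-\frac{b\alpha}a\Bigr]_1^L+\int_1^L\frac{b'y'\alpha}a\,dx+\int_1^Lb\alpha\Bigl(\frac1a\Bigr)'dx .
\]
The right side is at most \(C(R)\), since \(|\alpha|\le\min(|y'|,\pi/2)\) and \(1/a\) is monotone. From \(b'>1\) we get \(2B\le b^2\), and so \(2W(0)\le2W\le b^2+y'^2\). Since \(a\le x\),
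\[
 2W(0)\log L\le\int_1^L\frac{b^2+y'^2}a\,dx\le C(R).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:oscillation}
There is \(\delta>0\) such that a maximal graph solution with \(0<W(0)<\delta\) has at least three critical points.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with \(n\to\infty\) and \(W(0)\to0\). Divide \(y-y_*\) by the length of the vector \((y(0)-y_*,y'(0))\). A subsequence converges in \(C^2_{\mathrm{loc}}(\R)\) to a nonzero solution of \(\eta''-x\eta'+4\eta=0\). Then \(\zeta=\eta'\) is a nonzero solution of \(\zeta''-x\zeta'+3\zeta=0\). So is \(\zeta_0=x^3-3x\), and hence
\[
 (\zeta/\zeta_0)'=\beta\,e^{x^2/2}/\zeta_0^2
\]
for a constant \(\beta\). If \(\beta=0\), then \(\zeta\) has three zeros. If \(\beta\ne0\), then \(\zeta/\zeta_0\) maps each of the four components of \(\{\zeta_0\ne0\}\) onto \(\R\), and \(\zeta\) has four zeros. These zeros are simple, so they persist along the sequence. This is a contradiction.
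\end{proof}

\begin{lemma}\label{lem:neck}
There is \(R_1\) such that \(W\le R_1\) at every critical point of a graph solution which lies between two points where \(y=y_*\).
\end{lemma}

\begin{proof}
Let \((x_1,y_1)\) be the critical point. By symmetry we may assume \(x_1\ge0\). We may also assume that \(\epsilon=\cE(x_1)=e^{-B(y_1)}\) is smaller than a fixed constant, so that in particular \(|y_1-y_*|>1/4\). From \(x_1\) to the next point where \(y=y_*\), the function \(y\) is strictly monotone. On this arc
\begin{equation}\label{eq:neck}
 0<\cE\le\epsilon,\qquad
 \Bigl|\frac{d\cE}{dy}\Bigr|=ae^{-B}|\sin\alpha|,\qquad
 \Bigl|\frac{dx}{dy}\Bigr|\ge\cos\alpha=\cE e^B,
\end{equation}
and \(\cE\) is monotone. Let \(\bar x\) be the point of the arc where \(|y-y_*|=1/4\). After \(\bar x\) we have \(e^{-B}\ge c\) and \(\cos\alpha\le C\epsilon\), so \(|\sin\alpha|\ge1/2\). Therefore \(\cE\) drops by at least \(c\,a(\bar x)\). This gives \(a(\bar x)\le C\epsilon\), and hence \(\bar x\le C_1\epsilon\).

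By \eqref{eq:weight}, there are \(0<y_-<1/4\) and \(y_+>1\), independent of \(n\), such that the integral of \(e^{-B}\) outside \([y_-,y_+]\) is at most \(1/(2C_1)\). Suppose that \(y_1\notin[y_-,y_+]\), and let \(y_\pm\) be the nearer endpoint. Between \(y_1\) and \(y_\pm\) we have \(a\le C_1\epsilon\), so \eqref{eq:neck} gives first \(\cE\ge\epsilon/2\) and then
\[
 \frac\epsilon2\,\Bigl|\int_{y_1}^{y_\pm}e^B\,dy\Bigr|\le\bar x\le C_1\epsilon .
\]
By \eqref{eq:weight} again, \(y_1\) lies in a compact subset of \((0,\infty)\) independent of \(n\). Thus \(W(x_1)=B(y_1)\) is bounded.
\end{proof}

\subsection*{The shooting argument}
For \(\xi>0\), consider the solution of \eqref{eq:ode} which leaves \((-\xi,0)\) with \(\alpha=\pi/2\). With \(y\) as the parameter, this initial value problem reads
\begin{equation}\label{eq:ivp}
 e^{-B}\cos\alpha=-\int_0^ya(x)\,e^{-B}\sin\alpha\,dy,\qquad x=-\xi+\int_0^y\cot\alpha\,dy .
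\end{equation}
As \(e^{-B}\) increases on \([0,y_*]\), the contraction principle gives a unique solution for small \(y\), depending continuously on \(\xi\). It has \(\cos\alpha>0\) for small \(y>0\), so it defines a maximal graph solution \(y_\xi\). Since \(W\) decreases for \(x<0\), this solution extends beyond \(x=0\). It is nonconstant, so \(W(0)>0\). Let
\[
 U=\{\xi>0:\ y_\xi\text{ has at least three critical points}\}.
\]
This set is open.

\begin{lemma}\label{lem:shooting}
The set \(U\) is nonempty, and \(\xi_*=\inf U\) satisfies \(0<\xi_*\le\xi_0\). The solution \(y_{\xi_*}\) has \(W(0)\ge\delta\). It has exactly two critical points, a maximum \(x_1\) and a minimum \(x_2\). They satisfy \(x_1<x_2\le C\), and \(W\le R_1\) on \([x_1,x_2]\).
\end{lemma}

\begin{proof}
Let \(\xi\ge4\). The function \(y_\xi\) increases at least until it reaches \(y_*\). Suppose that \(y_\xi\le1/3\) on \((-\xi,-\xi/2]\). Then \(-b\ge2\) on this interval, and integrating \eqref{eq:graph} gives
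\[
 0>\alpha(-\xi/2)-\pi/2\ge-\xi/3+\xi,
\]
which is absurd. So \(y_\xi\) crosses \([1/6,1/3]\) while \(x\le-\xi/2\). During this crossing, either \(\cos\alpha\ge1/2\) somewhere, or \(\sin\alpha\ge1/2\) throughout. In both cases \(\cE\ge c\) at the end of the crossing, by \eqref{eq:energy}. Hence \(W(-\xi/2)\le C\). Lemma~\ref{lem:growth}, applied to the reflected solution, gives \(W(0)<\delta\) once \(\xi\ge\xi_0\). By Lemma~\ref{lem:oscillation}, \([\xi_0,\infty)\subset U\).

If \(\xi\in U\), Lemma~\ref{lem:neck} applies to the first two critical points of \(y_\xi\). At the first of them, \eqref{eq:ivp} and \eqref{eq:weight} give \(e^{-R_1}\le\cE\le C\xi\). So \(\xi_*>0\). As \(U\) is open, \(\xi_*\notin U\). Lemma~\ref{lem:oscillation} now gives \(W(0)\ge\delta\) for \(y_{\xi_*}\).

Take \(\xi_j\in U\) tending to \(\xi_*\). For large \(j\) the corresponding solutions have \(W(0)\ge\delta/2\). By Lemma~\ref{lem:growth}, their second critical points lie in \(x\le C\). Between a point just after the start and the second critical point, \(W\) is bounded by its values at the two ends, by \eqref{eq:energy}. So these arcs stay in a compact subset of the phase space of \eqref{eq:graph}, and a subsequence converges to an arc of \(y_{\xi_*}\). The first two critical points converge to a maximum and a minimum of \(y_{\xi_*}\), at which \(W\le R_1\). There is no third critical point, since \(\xi_*\notin U\).
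\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spheres}]
Let \(y=y_{\xi_*}\), defined on \((-\xi_*,x_e)\). On the final arc \(x_2<x<x_e\) it is increasing, and we use \(y\) as a parameter. Put
\[
 \rho=\frac{dx}{dy}=\cot\alpha>0,\qquad Z=b\rho-a=-\frac{\dot\alpha}{\sin\alpha}.
\]
Then
\begin{equation}\label{eq:Z}
 \frac{d\rho}{dy}=(1+\rho^2)Z,\qquad \frac{dZ}{dy}=b(1+\rho^2)Z+(b'-a')\rho .
\end{equation}

\emph{Step 1: \(Z<0\) on the final arc.} This holds just after the minimum \(x_2\). By \eqref{eq:derivatives} and \eqref{eq:Z}, \(dZ/dy>0\) at every zero of \(Z\). So if \(Z\) has a zero, then \(Z>0\) from there on, and \(y'\) is positive and decreasing. Equation~\eqref{eq:graph} shows that
\[
 \Bigl|\int_{x_2}^xb\,dx\Bigr|\le\sqrt n\,Y+\pi/2 .
\]
If \(x_e<\infty\), maximality forces \(y\to Y\). The integral then diverges, because \(y'\) is bounded and \(B\to\infty\). If \(x_e=\infty\), then \(y'\to0\), and the bound on the integral forces \(y\to y_*\). Then \(W\to0\), contrary to \(W\ge W(0)\ge\delta\). So \(Z\) has no zero.

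\emph{Step 2: the arc reaches \(y=Y\) orthogonally.} By Step 1 the final arc is convex, so \(x_e<\infty\). If it ended at a height less than \(Y\), then \(\alpha\) would reach \(\pi/2\) there, with \(\dot\alpha=a(x_e)>0\). For all \(\xi\) near \(\xi_*\), the solution would then also become vertical after exactly two critical points. This is impossible, as \(\xi_*\) lies in the closure of \(U\). Hence \(y\to Y\), and \(0<\rho<a/b\to0\).

\emph{Step 3: the hypersurface.} Let \(M\) be generated by the closed profile curve. Near either end, \(M\) is a \(C^1\) graph \(u=u(\theta)\) over a neighborhood in \(\sphere^n\) of an extreme level of \(\theta\). It is minimal away from that level, which has codimension at least two. So it solves the minimal surface equation weakly, and it is smooth. It is embedded because \(x\) increases strictly along the profile.

Choose a function \(\tilde y\) with positive derivative along the profile which agrees with \(y\) near both ends. The curves \((x,(1-t)y+t\tilde y)\), \(0\le t\le1\), are embedded and agree near their ends. They generate a smooth isotopy from \(M\) to a graph over the equator \(\{u=0\}\). So \(M\) is isotopic to this equator. No other equator is invariant, and \(x\) is nonconstant on \(M\). Hence \(M\) is not an equator.

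\emph{Step 4: the curvature bound.} We claim that along the whole profile
\begin{equation}\label{eq:bounds}
 |u|\le C,\qquad\cos\alpha\le Cy,\qquad|\dot\alpha|\le C .
\end{equation}
Before \(y\) first reaches \(y_*\), \eqref{eq:ivp} gives \(\cos\alpha\le\xi_0y\). Afterwards \(y\ge y(x_2)\ge c\). This proves the second bound.

Let \(x_3\) be the point of the final arc where \(y=2\). If \(x_3-1\ge\max(x_2,2)\), then convexity gives \(y'(x_3-1)\le2\), and hence \(W(x_3-1)\le C\). Since \(W(0)\ge\delta\), Lemma~\ref{lem:growth} bounds \(x_3\). So \(x_3\le C\) in any case. For \(x\le x_3\) we now have \(|x|\le C\), \(y\le C\) and \(|b|\le C/y\), and \eqref{eq:bounds} follows from \eqref{eq:ode}.

For \(x\ge x_3\) we have \(y\ge2\). The formulas for \(b\) and \(b'\) then give \(b\ge y\) and \(b'\le C(1+b^2/n)\). By Step 1,
\[
 0<\frac{dx}{dy}<\frac ab\le\frac xy .
\]
Hence \(0<x\le Cy\le C\sqrt n\), which bounds \(u\). Also
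\(ab'/b^2\le C(x/y^2+a/n)\le K\) for a constant \(K\) independent of \(n\). Since \(Z<0\) and \(\rho<a/b\), \eqref{eq:Z} yields
\[
 \frac{dZ}{dy}\le bZ+\frac{ab'}b\le b(Z+K).
\]
If \(Z+K<0\) somewhere, then from there on \(d\rho/dy\le Z\le-\beta e^B\) for some \(\beta>0\). As \(e^B\) is not integrable at \(Y\), this contradicts \(\rho>0\). So \(|\dot\alpha|\le|Z|\le K\), and \eqref{eq:bounds} is proved.

By \eqref{eq:curvatures} and \eqref{eq:bounds}, \(|\kappa|+|\lambda_0|\le C\sqrt n\) and \(|\lambda_1|+|\lambda_2|\le C\). Minimality reads \(\kappa+\lambda_0+\lambda_2+(l-2)(\lambda_1+\lambda_3)=0\), so \(|\lambda_3|\le C\) too. Therefore
\[
 S=\kappa^2+\lambda_0^2+\lambda_2^2+(l-2)(\lambda_1^2+\lambda_3^2)\le Cn.\qedhere
\]
\end{proof}

\section{Uniform tubes and calibrations}\label{sec:tubes}

Let \(M^n\subset\sphere^{n+1}\) be any closed connected embedded minimal hypersurface, with principal curvatures \(\lambda_1,\dots,\lambda_n\). Its normal exponential map and the Jacobian of this map are
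\[
 E(x,t)=\cos t\,x+\sin t\,\nu(x),\qquad J(x,t)=\prod_i(\cos t-\lambda_i\sin t).
\]
The next lemma is \cite[Lemma~5.1]{TTXY}, where it is deduced from Howard's rolling theorem \cite{Howard}. We include the standard touching argument.

\begin{lemma}\label{lem:tube}
If \(0<t_1<\pi/2\) and \(|\lambda_i|\tan t_1<1\) on \(M\) for all \(i\), then \(E\) embeds \(M\times(-t_1,t_1)\).
\end{lemma}

\begin{proof}
On this set \(J>0\), so \(E\) is a local diffeomorphism. The function \(\log J\) is strictly concave in \(t\), and its derivative at \(t=0\) is \(-H=0\). Hence \(t\,\partial_t\log J<0\) for \(t\ne0\).

Let \(\tau\in(0,t_1]\) be maximal such that \(E\) is injective on \(M\times(-\tau,\tau)\), and suppose \(\tau<t_1\). By compactness, two distinct points of \(M\times[-\tau,\tau]\) have the same image. As \(E\) is open, both are boundary points. Small neighborhoods of them in the open tube map to disjoint smooth domains whose boundaries touch. At the point of contact, the tangential divergences of the two outward unit normals have nonnegative sum. But each equals \((t/|t|)\,\partial_t\log J<0\), a contradiction.
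\end{proof}

The following calibration is a form of Lawlor's curvature criterion \cite{Lawlor}. Lemma~\ref{lem:tube} removes the hypothesis on the normal radius which that criterion requires.

\begin{proposition}\label{prop:calibration}
If \(n+2S\le(n+1)^2/20\) everywhere on \(M\), then the cone over \(M\) is area-minimizing.
\end{proposition}

\begin{proof}
The hypothesis forces \(n\ge18\). Put \(t_0=3/(n+1)\). For \(|t|\le t_0\) we have \(|\tan t|\le1.01|t|\), so \(|\lambda_i\tan t|\le3.03/\sqrt{40}<1/2\). Now \(\log(1-\sigma)\ge-\sigma-\sigma^2\) for \(|\sigma|\le1/2\), and \(\log\cos t\ge-\frac12\tan^2t\). With \(H=0\), these inequalities give
\begin{equation}\label{eq:J}
 J^2\ge1+2\log J\ge1-(n+2S)\tan^2t\ge1-\frac{t^2}{2t_0^2}.
\end{equation}

By Lemma~\ref{lem:tube}, the map \((r,x,t)\mapsto rE(x,t)\) gives coordinates on a neighborhood of the wedge \(\{r>0,\ |t|\le t_0\}\) in \(\R^{n+2}\). The volume element is \(r^{n+1}J\,dr\,dt\,d\mu\), and \(\partial_r\), \(r^{-1}\partial_t\) are orthonormal. Let \(h(t)=1-t^2/t_0^2\). Define
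\[
 X=\frac1J\Bigl(\frac hr\,\partial_t-\frac{h'}{n+1}\,\partial_r\Bigr)
\]
on the wedge, and \(X=0\) elsewhere. By \eqref{eq:J},
\[
 J^2|X|^2=h^2+\frac{4t^2}{9t_0^2}\le1-\frac{5t^2}{9t_0^2}\le J^2 .
\]
So \(|X|\le1\). Along the cone, \(X\) is the unit normal. Inside the wedge,
\[
 r^{n+1}J\operatorname{div}X=\partial_t(r^nh)-\partial_r\Bigl(\frac{r^{n+1}h'}{n+1}\Bigr)=0 .
\]
The field \(X\) is tangent to the sides of the wedge and bounded near the origin. Therefore \(\operatorname{div}X=0\) on \(\R^{n+2}\) in the sense of distributions.

The mollifications of \(X\) are smooth, divergence-free and of length at most one. The flux of each through a truncated cone equals its flux through any competitor, and so is at most the mass of the competitor. Since \(X\) is continuous near the cone away from the vertex, these fluxes converge to the area of the truncated cone.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

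\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) is Proposition~\ref{prop:products}. The \(\mathbb Z_2\)-Betti numbers of these hypersurfaces sum to \(2^{k+3}\ge16\). For an isoparametric hypersurface the sum is \(2g\le12\) \cite{Munzner}. So they are not isoparametric.

For (b), choose an integer \(p\ge\max(2,p(1))\) with \(2C(1)p^{-1/2}<\varepsilon\). Put \(m=2p+1\) and \(D=2^m\). Let \(n+2=2l\) be a multiple of \(D\). Then \(\R^{2l}\) carries a Clifford system \(P_0,\dots,P_m\), and \(l-m-1\ge4^p-2p-2\ge p\). Apply Proposition~\ref{prop:products} with
\[
 k=1,\qquad p_0=p_1=p,\qquad p_2=l-m-1 .
\]
The resulting hypersurface \(M\subset\sphere^l\) satisfies \(|S/\dim M-3|<\varepsilon/2\). In the notation of Lemma~\ref{lem:lift} it equals \(y^{-1}(\Gamma)\), where
\[
 \Gamma=\{(x_0\omega_0,x_1\omega_1):x\in\Sigma,\ \omega_0,\omega_1\in\sphere^p\}
\]
is a closed connected embedded hypersurface of the open unit ball of \(\R^{m+1}\). By that lemma, a component of \(\pi^{-1}(\Gamma)\) is a closed embedded minimal hypersurface of \(\sphere^{n+1}\) with \(|S/n-7|<\varepsilon\). It has \(S>6n\), so it is not isoparametric and it contradicts (ii).
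\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
All these hypersurfaces have \(S\le8n\), and \(17n\le(n+1)^2/20\) for \(n\ge340\). So Proposition~\ref{prop:calibration} applies. For fixed \(k\) and large \(n\), there are at least \(c(k)n^{k+1}\) partitions of \(n-k\) into \(k+2\) parts of size at least \(p(k)\). The Poincar\'e polynomial \((1+t^k)\prod(1+t^{p_i})\) determines the partition. Since \(k\) is arbitrary, the assertion on growth follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
The hypersurfaces of Proposition~\ref{prop:spheres} have \(S\le Cn\) with \(C\) independent of \(n\). For large \(n\) they satisfy the hypothesis of Proposition~\ref{prop:calibration}.
\end{proof}

\begin{corollary}
For every sufficiently large \(N\) there is a singular area-minimizing hypersurface in \(\R^N\) which is the image of a hyperplane under a bi-Lipschitz homeomorphism of \(\R^N\).
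\end{corollary}

\begin{proof}
For even \(N\), take the cone of Theorem~\ref{thm:sphere}. By isotopy extension, a diffeomorphism of the unit sphere carries an equator to its link. The homogeneous extension of degree one of this diffeomorphism is bi-Lipschitz. For odd \(N\), take the product with \(\R\).
\end{proof}

\begin{remark}
We have not settled the standard or the refined version of Chern's conjecture, nor assertion (i) for \(j\ge2\). In Theorem~\ref{thm:main} the function \(S/n\) is only shown to be nearly constant, and the dimension grows as the error shrinks. The theorem is therefore consistent with the local finiteness result of \cite{TTXY}. It does restrict how the refined version could be proved. No argument for it can tolerate a small oscillation of \(S/n\) uniformly in the dimension, and the same is true of any argument for the expected bound \(S\le5n\).
\end{remark}

\begin{thebibliography}{99}

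\bibitem{BDG} E.~Bombieri, E.~De Giorgi, and E.~Giusti, Minimal cones and the Bernstein problem, \emph{Invent. Math.} \textbf{7} (1969), 243--268.

\bibitem{CarlottoSchulz} A.~Carlotto and M.~B.~Schulz, Minimal hypertori in the four-dimensional round sphere, \emph{Ars Inven. Anal.} (2023).

\bibitem{Chang} S.~P.~Chang, On minimal hypersurfaces with constant scalar curvatures in \(\sphere^4\), \emph{J. Differential Geom.} \textbf{37} (1993), 523--534.

\bibitem{Chern} S.~S.~Chern, \emph{Minimal Submanifolds in a Riemannian Manifold}, Technical Report No.~19, University of Kansas, Lawrence, 1968.

\bibitem{CdCK} S.~S.~Chern, M.~do Carmo, and S.~Kobayashi, Minimal submanifolds of a sphere with second fundamental form of constant length, in \emph{Functional Analysis and Related Fields}, Springer, New York, 1970, pp.~59--75.

\bibitem{DingXin} Q.~Ding and Y.~L.~Xin, On Chern's problem for rigidity of minimal hypersurfaces in the spheres, \emph{Adv. Math.} \textbf{227} (2011), 131--145.

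\bibitem{FKM} D.~Ferus, H.~Karcher, and H.~F.~M\"unzner, Cliffordalgebren und neue isoparametrische Hyperfl\"achen, \emph{Math. Z.} \textbf{177} (1981), 479--502.

\bibitem{GTYZ} J.~Ge, H.~Tan, W.~Yan, and Y.~Zhang, preprint on the second gap with constant cubic trace, as cited in \cite{LXXZ}; see also arXiv:2512.08342.

\bibitem{Guan} S.~Guan, The second gap for minimal hypersurfaces in the unit sphere with constant cubic trace, arXiv:2609.26852 (2026).

\bibitem{Howard} R.~Howard, Blaschke's rolling theorem for manifolds with boundary, \emph{Manuscripta Math.} \textbf{99} (1999), 471--483.

\bibitem{Hsiang} W.-Y.~Hsiang, Minimal cones and the spherical Bernstein problem, I, \emph{Ann. of Math. (2)} \textbf{118} (1983), 61--73.

\bibitem{HsiangLawson} W.-Y.~Hsiang and H.~B.~Lawson, Jr., Minimal submanifolds of low cohomogeneity, \emph{J. Differential Geom.} \textbf{5} (1971), 1--38.

\bibitem{HsiangSterling} W.-Y.~Hsiang and I.~Sterling, Minimal cones and the spherical Bernstein problem, III, \emph{Invent. Math.} \textbf{85} (1986), 223--247.

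\bibitem{IlmanenWhite} T.~Ilmanen and B.~White, Sharp lower bounds on density for area-minimizing cones, \emph{Camb. J. Math.} \textbf{3} (2015), 1--18.

\bibitem{Lawlor} G.~R.~Lawlor, A sufficient criterion for a cone to be area-minimizing, \emph{Mem. Amer. Math. Soc.} \textbf{91} (1991), no.~446.

\bibitem{Lawson} H.~B.~Lawson, Jr., Local rigidity theorems for minimal hypersurfaces, \emph{Ann. of Math. (2)} \textbf{89} (1969), 187--197.

\bibitem{LXXZ} J.~Li, H.~Xu, Z.~Xu, and E.~Zhao, On Chern conjecture for complete minimal hypersurfaces with constant scalar curvature in spheres, arXiv:2611.40480 (2026).

\bibitem{Munzner} H.~F.~M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren, I and II, \emph{Math. Ann.} \textbf{251} (1980), 57--71, and \textbf{256} (1981), 215--232.

\bibitem{PengTerng} C.~K.~Peng and C.~L.~Terng, Minimal hypersurfaces of spheres with constant scalar curvature, in \emph{Seminar on Minimal Submanifolds}, Ann. of Math. Stud., vol.~103, Princeton University Press, 1983, pp.~177--198.

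\bibitem{Radeschi} M.~Radeschi, Clifford algebras and new singular Riemannian foliations in spheres, \emph{Geom. Funct. Anal.} \textbf{24} (2014), 1660--1682.

\bibitem{Simons} J.~Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math. (2)} \textbf{88} (1968), 62--105.

\bibitem{TTXY} H.~Tan, Z.~Tang, Y.~Xie, and W.~Yan, Chern's conjecture with constant cubic trace, arXiv preprint, September 2026.

\bibitem{TangZhang} Z.~Tang and Y.~Zhang, Minimizing cones associated with isoparametric foliations, \emph{J. Differential Geom.} \textbf{115} (2020), 367--393.

\bibitem{Tomter} P.~Tomter, The spherical Bernstein problem in even dimensions and related problems, \emph{Acta Math.} \textbf{158} (1987), 189--212.

\bibitem{XuXu} H.~W.~Xu and Z.~Y.~Xu, On Chern's conjecture for minimal hypersurfaces and rigidity of self-shrinkers, \emph{J. Funct. Anal.} \textbf{273} (2017), 3406--3425.

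\end{thebibliography}
\end{document}
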